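\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}

\newcommand{\re}{\mathbb{R}}
\newcommand{\cpx}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\kk}{\Bbbk}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\eps}{\epsilon}
\newcommand{\lmd}{\lambda}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{exm}[theorem]{Example}
\numberwithin{equation}{section}

\title{A Linear Degree Bound for Hilbert's 17th Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $f$ be a polynomial of degree $d$ that is nonnegative on $\re^n$. By Artin's theorem, $qf$ is a sum of squares for some nonzero sum of squares $q$. We prove that $q$ can be chosen of degree at most $C(n)\,d$, where $C(n)$ depends only on $n$. This growth in $d$ is optimal for every $n\ge2$. The published bounds are quadratic in $d$ for $n=2$, an order that goes back to Hilbert, and a tower of exponentials in general. For compact semialgebraic sets described with a ball constraint, we obtain Positivstellensatz certificates whose degree is linear in the sum of the input degrees and independent of the coefficients. Both results follow from a theorem on smooth projective varieties without real points: if $L$ is very ample and exceeds the canonical class by an effective divisor, then zero is a nontrivial sum of squares of sections of $C(n)L$. The constant comes from a compactness argument and is not explicit.
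\end{abstract}

\section{Introduction}

For a semialgebraic set $K\subseteq\re^n$, let $P_d(K)$ denote the cone of polynomials of degree at most $d$ that are nonnegative on $K$. Nie \cite{Nie} described its boundary by discriminants, and deduced that it typically has neither a log-polynomial barrier nor a linear matrix inequality representation. Scheiderer \cite{Sch} showed that $P_d(\re^n)$ is in general not even a projection of a spectrahedron. The exact description that remains is Artin's \cite{Art}: $f\in P_d(\re^n)$ if and only if there is a nonzero sum of squares (SOS) $q$ such that $qf$ is SOS. Once the degree of $q$ is fixed, finding $q$ is a semidefinite feasibility problem. How large must this degree be? Let $\beta(n,d)$ be the least degree that suffices for all $f\in P_d(\re^n)$. We determine its order of growth in $d$.

For $n=2$, that is, for ternary forms, Hilbert's argument of 1893 \cite{Hil} gives $\beta(2,d)=O(d^2)$. Blekherman, Smith and Velasco \cite{BSV} found sharp bounds on curves, and proved that $\beta(2,d)$ grows at least linearly. With Sinn \cite{BSSV}, they sharpened the upper bounds on several classes of surfaces, but the order in $d$ remains quadratic. For general $n$, the best published bound that we know is
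\[
2^{2^{2^{d^{4^n}}}},
\]
due to Lombardi, Perrucci and Roy \cite{LPR}. For $d=4$, there is a lower bound linear in $n$ \cite{BGP}. Much smaller upper bounds are known if they may depend on the minimum of $f$, as in Reznick's theorem \cite{Rez95}. These tend to infinity at the boundary of the cone, and no finite list of multipliers serves the whole cone \cite{Rez05}.

\bigskip\noindent
{\bf Contributions} \quad
We prove that
\[
\beta(n,d)\le C(n)\,d .
\]
Hence $\beta(n,d)$ has exact order $d$ for each $n\ge2$ (Theorem~\ref{thm:H17}). If $K=\{g_1\ge0,\dots,g_s\ge0\}$ has a ball constraint and $f>0$ on $K$, we obtain an identity $\tau_1f=1+\tau_0$ in the preordering of the $g_i$, of degree $O_n(\deg f+\sum\deg g_i)$ (Corollary~\ref{cor:compact}). Without the multiplier $\tau_1$, no bound independent of the coefficients exists \cite{Ste}. Both results are deduced from Theorem~\ref{thm:main}, on varieties without real points.

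The difficulty is that such a variety may come arbitrarily close to having real points. We study complex points at which many real rational functions take nearly real values. Section~\ref{sec:curve} shows that these points propagate along curves as true real points do. Section~\ref{sec:var} deduces that they occupy only a small part of the variety. Section~\ref{sec:sos} converts this into an exact SOS identity. The applications are in Sections~\ref{sec:Rn} and~\ref{sec:K}, and the tools are collected in Section~\ref{sec:pre}.

Several ideas are borrowed. The alternative in Section~\ref{sec:curve}, that a real arc either travels far or turns, is the principle behind Vitushkin's entropy bounds (see \cite{YC}). $L^2$ methods were applied to Hermitian sums of squares by Catlin and D'Angelo \cite{CD} and Varolin \cite{Var}. The basis chosen in Section~\ref{sec:sos} is a variant of Forster's isotropic position \cite{For}.

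\section{Some preliminaries}\label{sec:pre}

\subsection{Notations}

Throughout, $V$ is a smooth, projective, geometrically irreducible variety over $\re$ of dimension $n\ge1$. We identify it with its set of complex points. Line bundles are defined over $\re$ and written additively, and $\omega_V$ is the canonical bundle. The space of real sections of $A$ is $H^0(A)$, and its dimension is $h^0(A)$. For a tuple $S$ of sections, put
\[
|S|^2=\sum|S_i|^2,\qquad S\cdot S=\sum S_i^2 .
\]
Both expressions are multiplicative under tensor products of tuples. The distance between points of a projective space is the sine of their angle.

For a very ample bundle $A$ we have
\begin{equation}\label{eq:A}
h^0(A)\le A^n+n,\qquad h^0(\omega_V+(n+1)A)\ge A^n .
\end{equation}
The first inequality follows by restricting to successive hyperplane sections. For the second, the Koszul complex and Kodaira vanishing show that the sections take arbitrary values on a transversal intersection of $n$ members of $|A|$.

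Call $L$ \emph{admissible} if it is very ample and $h^0(L-\omega_V)>0$. Multiplication by a fixed section then embeds $H^0(\omega_V+tL)$ in $H^0((t+1)L)$. By \eqref{eq:A}, after replacing $L$ by $(n+2)L$ we have
\begin{equation}\label{eq:hilb}
(n+2)^{-n}\,t^nL^n\le h^0(tL)\le(n+1)\,t^nL^n\qquad(t\ge1).
\end{equation}
A real rational function has \emph{level} at most $m$ if it is a quotient of two elements of $H^0(mL)$.

\subsection{Analytic sets and $L^2$ estimates}

We use three facts about analytic sets; see \cite{Chi,Dem}.
\begin{itemize}
\item (Lelong) If $Z$ is an analytic set of pure dimension $n$ in a ball $B(p,\varrho)\subset\cpx^N$, $p\in Z$, and $F$ is holomorphic, then $\int_Z|F|^2\ge c_n\varrho^{2n}|F(p)|^2$. The constant $c_n>0$ is independent of $N$.
\item (Bishop) Effective analytic cycles of fixed dimension and locally bounded volume form a relatively compact family. Supports converge along with the cycles, and so do proper intersection numbers.
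\item Under a holomorphic map from an $l$-dimensional analytic set to $\cpx^c$, the fibers have dimension at most $l-c$ (and are empty if $l<c$) outside a countable union of complex submanifolds of positive codimension. This union meets $\re^c$ in a null set.
\end{itemize}

\begin{theorem}[H\"ormander; see {\cite[Chap.~VIII]{Dem}}]\label{thm:hor}
Let $t$ be a local biholomorphism from a Stein manifold to $\cpx^n$, and pull back the Euclidean metric. For plurisubharmonic $\varphi$ and a $\bar\partial$-closed $(0,1)$-form $\alpha$ with $\int|\alpha|^2e^{-\varphi}<\infty$, the equation $\bar\partial w=\alpha$ has a solution with
$\int|w|^2e^{-\varphi}(1+|t|^2)^{-2}\le C_n\int|\alpha|^2e^{-\varphi}$.
\end{theorem}

\begin{theorem}[Skoda \cite{Sko}]\label{thm:sko}
Let $S\ne0$ be a tuple of sections of $A$, and let $B$ have a smooth semipositive metric. If $F$ is a section of $\omega_V+(n+2)A+B$ with $I=\int_V|F|^2|S|^{-2(n+2)}<\infty$, then $F=\sum S_jh_j$ for sections $h_j$ of $\omega_V+(n+1)A+B$ with
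$\sum_j\int_V|h_j|^2|S|^{-2(n+1)}\le(n+1)I$.
\end{theorem}

\subsection{Ultrapowers}

Limits are taken along a nonprincipal ultrafilter on the positive integers; see \cite{Gol}. An \emph{internal} object is the class of a sequence of ordinary objects, and ${}^*\cpx$ is the field of internal complex numbers. The \emph{standard part} $\st\xi\in\P^1(\cpx)$ is the limit of the sequence. We call $\xi$ \emph{finite} if $\st\xi\ne\infty$, and \emph{infinitesimal} if $\st\xi=0$. Thus ``finitely many'' always means a number bounded along the sequence. Write $\xi\lesssim\zeta$ if $|\xi|\le C|\zeta|$ for a finite $C$, and $\xi\asymp\zeta$ if also $\zeta\lesssim\xi$.

\emph{Saturation} says that countably many internal conditions have a common solution if every finite subfamily has one. By Montel's theorem, an internal holomorphic function that omits $0$ and $1$ on a standard domain has a holomorphic standard part with values in $\P^1(\cpx)$.

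A subfield $R\subset{}^*\cpx$ is \emph{almost real} if $\st R\subseteq\P^1(\re)$. It need not lie in ${}^*\re$. Suppose $v_1,\dots,v_e\in\re$ are algebraically independent over the field $\st R\cap\re$. Dividing by the largest coefficient shows that
\begin{equation}\label{eq:gauss}
\textstyle\sum a_\alpha v^\alpha\asymp\max|a_\alpha|\qquad(a_\alpha\in R).
\end{equation}
The standard part of a quotient of two such sums is therefore determined by the standard parts of the ratios of their coefficients. In particular, $R(v)$ is almost real.

\begin{lem}\label{lem:full}
Every almost real field lies in an almost real field $R$ that is real closed, satisfies $\st R=\P^1(\re)$, and contains an element $\asymp\xi$ for every $\xi\in{}^*\cpx$. We call such an $R$ \emph{full}.
\end{lem}
\begin{proof}
Take $R$ maximal. The real place $\st$ extends to a real place on some real closure of $R$, and then to the algebraic closure. All extensions of a place to the algebraic closure are conjugate (see \cite{EP}). So this real closure embeds in ${}^*\cpx$ over $R$ compatibly with $\st$, and $R$ is real closed. A real number outside $\st R$ would be transcendental over $\st R\cap\re$, and could be adjoined. If $\xi\not\asymp a$ for all $a\in R$, then every nonzero polynomial in $\xi$ over $R$ has a single dominant term. So $\xi$ could be adjoined too.
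\end{proof}

\section{Almost real points on a curve}\label{sec:curve}

Let $\Lambda$ be an internal connected Riemann surface. Let $x:\Lambda\to\{|x|<1\}$ be a proper holomorphic map of finite degree $\mu$ with finitely many critical points. Let $\mc F$ be a countable field of internal meromorphic functions on $\Lambda$. Assume that each nonzero $g\in\mc F$ has finitely many zeros and poles, counted with multiplicity. Fix a countable set $\mc N\subset\Lambda$ containing all these zeros, poles and critical points.

A point $z\notin\mc N$ is \emph{almost real} if the field of values $\mc F(z)$ is almost real. We are given an almost real point $z_*$ with $x(z_*)=0$, and we assume:
\begin{itemize}
\item[(A1)] There are $v_1,\dots,v_e\in\re$, algebraically independent over $\st\mc F(z_*)\cap\re$, such that $\mc F'=\mc F(v)$ is closed under $d/dx$.
\item[(A2)] $\mc F$ contains a function $\alpha+\beta x$ with $\alpha$ finite and $\beta\in\re\setminus\{0\}$.
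\end{itemize}

\begin{prop}\label{prop:curve}
For some $g\in\mc F$, the set $\{\st g(z): z\text{ almost real}\}$ contains an interval.
\end{prop}

\begin{exm}
On the curve $y^2+\lmd^2(x^2+1)=0$, with $\lmd$ real and infinitesimal, every point with $x\in\re$ transcendental is almost real for the differential field $\Q(x,y)$. The curve has no real point, and the additional function $y/\lmd$ reveals this. Such functions will be supplied by Lemma~\ref{lem:sheet}.
\end{exm}

For the rest of this section, \emph{assume that Proposition~\ref{prop:curve} fails}. Call $z\notin\mc N$ a \emph{twin} if $\st g(z)=\st g(z_*)$ for all $g\in\mc F$. By \eqref{eq:gauss}, the same equality then holds for all $g\in\mc F'$, and $\mc F'(z)$ is almost real. By (A2), $x(z)$ is infinitesimal at every twin. We will reach a contradiction by constructing twins farther and farther from $z_*$.

Call a meromorphic function $g$ \emph{tame} if it has finitely many poles, with multiplicity, and is finite wherever $\st x$ lies in the open unit disc outside some discrete set. Tame functions form a ring, which is closed under $d/dx$ by Cauchy's estimates. Let $q(x)$ be a monic polynomial of finite degree that clears the poles of a tame $g$ and has no other roots. By the maximum principle, $qg$ is finite wherever $\st|x|<1$.

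For $g\in\mc F$, Montel's theorem gives a standard part of $g$ on a finite covering of a finitely punctured disc. So $1/(g-c)$ is tame for all but finitely many $c\in\Q$: it suffices that no branch of the standard part is identically $c$. The same argument applies on any annulus in $\Lambda$ of standard modulus. For all but finitely many $c\in\Q$, the function $1/(g-c)$ is finite on some concentric circle of that annulus.

\subsection{Discs and annuli}

\begin{lem}\label{lem:ray}
Let $R$ be full, and let $U\subset\Lambda$ be an open set with coordinate $w$ that contains a twin $z$. Suppose one of the following holds.
\begin{itemize}
\item[(a)] $U=\{|w|<T\}$, $w(z)=0$, and every $g\in\mc F$ has its Taylor coefficients at $z$ in $R$.
\item[(b)] $U=\{\Omega^{-1}<|w|<T\}$ with $\Omega$ infinite and $\Omega\le T\le\Omega^3$. Moreover $w(z)=1$, no point of $\mc N\cap U$ has $\st w=1$, and each Taylor coefficient at $z$ of a tame $g\in\mc F$ is within $\Omega^{-j}$ of $R$ for every standard $j$.
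\end{itemize}
Let $\tau\in R$ with $0<|\tau|\le T/2$, and with $|\tau|\ge1$ in case (b). Then the point $w=\tau W$ is a twin for all but countably many real $W\in(0,1)$.
\end{lem}

\begin{proof}
Put $W=w/\tau$ and fix $g\in\mc F$. We first show that its standard part $g_\tau(W)$ is real on the real axis. Replacing $g$ by $1/(g-c)$, we may assume that $g$ is tame, and finite on a circle $|W|=\theta$ with $1<\theta<3/2$. In case (b), we also make it finite on an inner circle $|w|\asymp\Omega^{-1}$ and on an outer circle $|w|\ge 3T/4$.

Let $q(W)$ be a polynomial of finite degree $p$ that clears the poles of $g$ in $U$, with largest coefficient $1$. Write $h=qg=\sum h_jW^j$. The $h_j$ with $j$ standard are finite. In case (b), $h\lesssim\Omega^{3p}$ on the inner and outer circles. So the coefficient of $w^j$ is at most $C\Omega^{3p}(C/\Omega)^{|j|}$ for all $j$, with $C$ finite. In both cases $\st h=\sum\st(h_j)W^j$ and $g_\tau=\st h/\st q$ are meromorphic on $|W|<1$.

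Fix a large standard $M$, and let $h^M$ be the part of $h$ with $|j|\le M$. Consider pairs $(q',h')$ with finite coefficients, where $q'$ is a polynomial in $W$ of degree at most $p$, and $h'$ has the same range of exponents as $h^M$. Impose the following condition.
\begin{itemize}
\item In case (a), $q'g\equiv h'\pmod{W^{M+1}}$.
\item In case (b), the first $2M+p+1$ Taylor coefficients of $q'g-h'$ at $w=1$ are $\lesssim\Omega^{3p-M}$.
\end{itemize}
The pair $(q,h^M)$ is a solution. In case (b), the condition is unchanged when the Taylor coefficients of $g$ are replaced by close elements of $R$. In case (a), it expresses $h'$ through $q'$. So the solutions are the vectors on which finitely many linear forms over $R$, including the coordinates, are finite. Choose a basis among these forms with determinant of largest modulus. By Cramer's rule, every solution is a combination of the dual basis with finite coefficients, and the dual basis consists of solutions over $R$. Hence there is a solution $(q',h')$ over $R$ with $\st q'\ne0$.

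Now consider $q'h^M-qh'=q(q'g-h')-q'(qg-h^M)$. In case (a), it is divisible by $W^{M+1}$. In case (b), it is a Laurent polynomial in $w$ with exponents in $[-M,M+p]$, so all its coefficients are $\lesssim\Omega^{3p-M}$. Since $1\le|\tau|\le\Omega^3$, its coefficient of $W^j$ is infinitesimal for $j<M/3-p$. In both cases, $g_\tau$ agrees at $0$ with the real function $\st h'/\st q'$ to an order tending to infinity with $M$. So $g_\tau$ has real Laurent coefficients.

As $\mc F$ and $\mc N$ are countable, for all but countably many real $W\in(0,1)$ the point $\tau W$ is almost real, and $\st g=g_\tau(W)$ there for all $g$. By our standing assumption, each $g_\tau$ is a constant.

It remains to identify the constant. View $\P^1(\cpx)$ as a sphere in $\re^3$, and average $g$ over $|w|=\varrho$. Here $0<\varrho\le T/5$, and $\varrho\ge1$ in case (b). The average is internally continuous in $\varrho$, so its standard parts form a connected set. Its standard part is $g_\tau$ whenever $\st|\tau/\varrho|=2$, and such a $\tau$ exists in $R$. This connected set therefore consists of values at almost real points, and is a single point. Letting $\varrho\to0$ in case (a), or taking $\varrho=1$ in case (b), shows that the point is $\st g(z)$.
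\end{proof}

\subsection{Clusters of critical points}

\begin{lem}\label{lem:cluster}
Let $z$ be a twin and $r>0$ an infinitesimal with $x(p)-x(z)\gtrsim r$ for each $p\in\mc N$. Let $R\supseteq\mc F'(z)$ be full, and let $\eps>0$ be standard. Then there is a twin $z'$ such that:
\begin{itemize}
\item $\xi=x(z')-x(z)$ lies in $R$, and $\xi\asymp r^\eps$;
\item $x(p)-x(z')\gtrsim r^\eps$ for each $p\in\mc N$;
\item for tame $g\in\mc F$, each $g^{(l)}(z')$, $l\ge0$, is within $r^j$ of $R$ for every standard $j$.
\end{itemize}
\end{lem}

\begin{proof}
Translate $x$ so that $x(z)=0$. Call a number \emph{moderate} if its modulus is at most $r^{-j}$ for some standard $j$, and \emph{negligible} if it is at most $r^j$ for all standard $j$. The moderate numbers modulo the negligible ones form Robinson's field $\KK$, which is complete for the valuation $\st(\log|\cdot|/\log r)$; see \cite{LR}. Let $\kk$ be the closure in $\KK$ of the image of the moderate elements of $R$. It is the completion of a real closed field with respect to a convex valuation, so it is real closed. Its intervals are uncountable, and $\st$ is defined and real on it.

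Choose $\rho\in R$ with $\rho\asymp r^\eps$, and put $X=x/\rho$. Let $\mc O=\kk\langle X\rangle$ be the ring of power series whose coefficients tend to $0$. By Weierstrass preparation and division \cite{BGR}, each nonzero element of $\mc O$ is a polynomial times a unit. Also, given a nonzero polynomial $\delta$, each element is a polynomial plus $\delta$ times an arbitrarily small element.

Let $\mc B$ be the countable ring generated by the tame elements of $\mc F$ and their derivatives. The Taylor coefficients at $z$ of any $g\in\mc B$ lie in $R$, and are moderate by Cauchy's estimates. So $g$ has a reduction $\hat g\in\kk[[X]]$.

\smallskip\noindent
{\it Step 1: the reductions are algebraic over $\mc O$.}
For a tuple $g=(g_1,\dots,g_p)$ from $\mc B$, let $q$ clear its poles as above. With indeterminates $\lmd=(\lmd_1,\dots,\lmd_p)$, put
\[
\Phi(x,\lmd,Y)=q(x)^\mu\prod_{x(\zeta)=x}\big(Y-\lmd\cdot g(\zeta)\big).
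\]
Its coefficients are holomorphic and finite on $|x|\le1/2$. So it reduces to $\hat\Phi\in\KK\langle X\rangle[\lmd,Y]$, with leading coefficient $\hat q^\mu\ne0$, and $\hat\Phi(X,\lmd,\lmd\cdot\hat g)=0$.

The closed $\kk$-span of the coefficients of $\hat\Phi$ is a Banach space of countable type. So its continuous $\kk$-linear functionals $\ell$ separate points \cite[\S2.7]{BGR}. Since $\hat g$ has coefficients in $\kk$, applying $\ell$ coefficientwise gives
\begin{equation}\label{eq:ell}
\ell(\hat\Phi)(X,\lmd,\lmd\cdot\hat g)=0,\qquad \ell(\hat\Phi)\in\mc O[\lmd,Y].
\end{equation}
For some $\ell$ the leading coefficient is nonzero. By the primitive element theorem, the field $\mc L$ generated by $\mc O$ and all the $\hat g$ has degree at most $\mu$ over $\operatorname{Frac}\mc O$.

\smallskip\noindent
{\it Step 2: a real branch.}
We algebraize $\mc L$ by Newton's method, in the manner of Elkik \cite{Elk}. Let $y$ be a primitive element integral over $\mc O$, with minimal polynomial $F$. Write its discriminant as a polynomial $\delta$ times a unit. Then $F'(y)$ divides $\delta$ in $\mc O[y]$. Choose $F_0\in\kk[X,Y]$, monic of the same degree in $Y$, such that $F_0-F$ is $\delta^2$ times a small polynomial. After division by $F'(y)^2$, the equation $F_0(y+F'(y)\eta)=0$ has a small solution $\eta\in\mc O[y]$ by contraction. Primitivity is an open condition, so $\vartheta=y+F'(y)\eta$ is a primitive element with minimal polynomial $F_0$.

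The series $\vartheta\in\kk[[X]]$ is algebraic over $\kk(X)$, and hence is a Nash germ \cite[\S8.1]{BCR}. Let $I=(\alpha,\beta)\subseteq(-1,1)$ be the largest interval around $0$ in $\kk$ to which it extends as a Nash function. It is bounded there, since $F_0$ is monic.

Each $\phi\in\mc L$ is a combination of powers of $\vartheta$ over $\mc O$, divided by a polynomial. So it defines a function on $I$ off a finite set. Let $\delta_0$ be the discriminant of $F_0$, so that $\delta_0\vartheta'\in\kk[X,\vartheta]$. Dividing the coefficients of $\phi$ by $\delta_0$ times its denominator gives
\begin{equation}\label{eq:approx}
\phi=\phi_0+\phi_1,\qquad\phi_0\in\kk(X,\vartheta),
\end{equation}
where $\phi_1$ and $\phi_1'$ are arbitrarily small elements of $\mc O[\vartheta]$. The function $\phi_0$ is a continuous semialgebraic map $I\to\P^1(\kk)$.

Call $a\in I$ \emph{general} if it is not the reduction of any $x(p)/\rho$ with $p\in\mc N$, and is not a root of the denominator chosen for any element of $\operatorname{Frac}\hat{\mc B}$. All but countably many $a$ are general. Evaluation at a general point is a homomorphism on $\operatorname{Frac}\hat{\mc B}$.

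\smallskip\noindent
{\it Step 3: the branch consists of twins.}
Let $a$ be general, with a lift $\tilde a\in{}^*\cpx$. Evaluating \eqref{eq:ell} at $a$ for all $\ell$ gives $\hat\Phi(a,\lmd,\lmd\cdot\hat g(a))=0$. The number $q(\rho\tilde a)$ is not negligible. So the values $g(\zeta)$ over $x=\rho\tilde a$ are moderate, and one of them reduces to $\hat g(a)$. This fiber is finite, so a single point $z_a$ in it satisfies
\begin{equation}\label{eq:match}
g(z_a)\ \text{ reduces to }\ \hat g(a)\in\kk\qquad\text{for all }g\in\mc B.
\end{equation}
Every element of $\mc F$ has a tame M\"obius transform over $\Q$. Hence $z_a$ is almost real.

Apply \eqref{eq:approx} to $\phi=\hat g$, for tame $g\in\mc F$. If $\st\phi_0$ were not constant on $I$, it would take each value in some real interval on a subinterval of $I$, and hence at a general point. This contradicts our standing assumption. Comparing with $a=0$ gives $\st g(z_a)=\st g(z)$. So $z_a$ is a twin.

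\smallskip\noindent
{\it Step 4: the branch reaches $1$ or $-1$.}
Suppose $-1<\alpha<\beta<1$. The one-sided Puiseux expansions of $\vartheta$ at $\alpha$ and $\beta$ embed $\mc L$ in fields of Puiseux series. By maximality of $I$, both expansions contain a fractional exponent. So at each endpoint, some element of $\hat{\mc B}$ has a fractional exponent. One of these two elements, or their sum, has one at both endpoints. Differentiating it repeatedly, we find $g\in\mc B$ such that $\hat g$ has negative order at both endpoints. Let $\sigma<0$ be its order at $\alpha$.

The expansions of $\phi=\hat g/\hat g'$ vanish at $\alpha$ and $\beta$, and that of $\phi'$ has the value $1/\sigma$ at $\alpha$. By \eqref{eq:match}, for general $a$ the number $\phi'(a)$ is the reduction of the value at $z_a$ of
\[
1-gg''/g'^2\in\mc F'.
\]
Since the $z_a$ are twins, $\st\phi'(a)$ does not depend on $a$. Choose $\phi_1$ in \eqref{eq:approx} with $\phi_1/(\beta-\alpha)$ and $\phi_1'$ infinitesimal on $[\alpha,\beta]$. Then $\st\phi_0'=1/\sigma$ throughout $I$, so $\phi_0$ has no pole in $I$. But $(\phi_0(\beta)-\phi_0(\alpha))/(\beta-\alpha)$ is infinitesimal. This contradicts the mean value theorem.

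Thus $I$ contains $(0,1)$ or $(-1,0)$. Choose $\tilde a\in R$ reducing to a point $a\in I$ whose standard part is nonzero and differs from that of every $x(p)/\rho$ and of every non-general point. Then $z'=z_a$ has the required properties.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:curve}]
Let $T$ be the radius of the largest disc around $0$ on which $x$ has an inverse through $z_*$. Lemma~\ref{lem:ray}(a), with a full $R\supseteq\mc F'(z_*)$, gives a twin $z$ with $x(z)\asymp T$ and $x(p)-x(z)\gtrsim T$ for each $p\in\mc N$. So $T$ is infinitesimal, and $(z,T)$ satisfies the hypothesis of Lemma~\ref{lem:cluster}.

For any such pair $(z,r)$, call a critical value $b$ of $x$ \emph{close} if $|b-x(z)|\le r^{\eps}$ for some standard $\eps>0$. Choose $(z,r)$ with as many close values as possible, and choose $\eps$ so that all of them lie within $r^{3\eps}$ of $x(z)$. Let $r_1$ be the minimum of $1/2$ and the distances from $x(z)$ to the other critical values.

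Take $z'$ and $\xi$ from Lemma~\ref{lem:cluster}. The component of $\{r^{3\eps}<|x-x(z)|<r_1\}$ through $z'$ is an annulus. It has a coordinate $w$ with $w(z')=1$ and $x=x(z)+\xi w^l$ for some $l\le\mu$. Lemma~\ref{lem:ray}(b) applies with
\[
\Omega=r^{-\eps/(2l)},\qquad T=(r_1/|\xi|)^{1/l}.
\]
It gives a twin $z_1$ with $x(z_1)-x(z)\asymp r_1$ and $x(p)-x(z_1)\gtrsim r_1$ for each $p\in\mc N$. Hence $r_1$ is infinitesimal, and is the distance to a critical value. That value is close for $(z_1,r_1)$, as are all the previous ones. This contradicts the choice of $(z,r)$.
\end{proof}

\section{Almost real points on a variety}\label{sec:var}

In this section $V$ has no real points, and $L$ is admissible and satisfies \eqref{eq:hilb}. Put $N=h^0(L)$. Embed $V$ in $\P^{N-1}$ by an \emph{arbitrary} basis $S$ of $H^0(L)$, and measure distances in this embedding.

\begin{theorem}\label{thm:few}
For $0<\delta,\eta\le1/4$ there is an integer $m=m(n,\delta,\eta)$ with the following property. For all $V,L,S$, there are real rational functions $g_1,\dots,g_m$ of level at most $m$ and a set $E\subset V$ with $|E|\le\delta N$ such that
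\[
\max_i\ \dist\big(g_i(z),\P^1(\re)\big)\ge1/m
\]
at every point $z$ with $\dist(z,E)>\eta$ where the $g_i$ are defined.
\end{theorem}

\subsection{Local bounds}

The next three lemmas hold for every $\delta'>0$. Each provides a set $E$ with $|E|\le\delta'N$. Their constants depend only on $n,\eta,\delta'$ and the numerical data in the statement, and never on $V,L,S$.

\begin{lem}\label{lem:vol}
Let $g$ be a tuple of $M$ real rational functions of level at most $m$, and let $0\ne P\in H^0(mL)$. Let $G\subset V\times(\P^1)^M$ be the closure of the graph of $g$, and let $\theta$ be the sum of the Fubini--Study forms of the factors $\P^1$. There is a set $E$ such that if $\dist(z,E)>\eta$, then the volume of $V$, the integral of $\theta^n$ on $G$, and the integral of $\theta^{n-1}$ on the divisor of $P$ in $G$, all taken over $B(z,\eta/2)$, are at most $C$.
\end{lem}
\begin{proof}
On $G$, the class $\theta$ is nef and $MmL-\theta$ is effective. So the sum of the three measures has total mass at most $C_1L^n\le C_2N$. Let $E$ consist of the centers of a maximal disjoint family of balls of radius $\eta/2$ and mass greater than $C_2/\delta'$.
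\end{proof}

\begin{lem}\label{lem:coord}
There are constants $M,\kappa,C$, a set $E$, and a list of at most $C$ tuples $s=(s_1,\dots,s_M)$ of real rational functions of level $1$, with the following property. If $\dist(z,E)>\eta$, then some $s$ in the list has $|s(z)|\le C$ and restricts to a finite proper holomorphic map from a neighborhood $X\subset B(z,\eta/2)$ of $z$ to the ball $B(s(z),\kappa/2)\subset\cpx^M$.
\end{lem}
\begin{proof}
For $p\in V$, represented by a unit vector, choose a real unit vector $\lmd_0$ with $|\lmd_0\cdot p|^2\ge1/2$. In the chart $\lmd_0\cdot\xi=1$, the Euclidean and projective distances on $B(p,1/4)$ are comparable, with absolute constants. Let $V_j$ be the part of $V$ within Euclidean distance $j\kappa$ of $p$. Choose $\kappa$, depending only on $\eta$, so that $V_4\subset B(p,\eta/4)$. By Lelong's inequality, $V$ is covered by the sets $V_1$ of at most $CN$ centers $p$. Include in $E$ the set from Lemma~\ref{lem:vol}, taken with $\delta'/2$. Then we need only consider centers for which $V_4$ has bounded volume.

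For such a center, $V_2$ has a $\kappa/100$-net of bounded size, again by Lelong's inequality. Let $U$ be the real span of $\lmd_0$ and of the real and imaginary parts of the net. Let $\lmd_1,\dots,\lmd_M$ be an orthonormal basis of $U$, padded with zeros. The map $\xi\mapsto(\lmd_i\cdot\xi)_{i\ge1}$ changes distances in $V_2$ by at most $\kappa/50$.

Let $\gamma_0,\dots,\gamma_M$ be independent standard Gaussian vectors in $\re^N$, with components $\gamma_i^\perp$ orthogonal to $U$. The expectation of
\[
\sup_{V_2}|\gamma_i^\perp\cdot\xi|^2\le C\int_{V_4}|\gamma_i^\perp\cdot\xi|^2
\]
is bounded. So with probability at least $1/2$, all these suprema are bounded by a constant. Independently, for a large constant $T$, the $U$-component of every $\gamma_i$ is within $1$ of $T\lmd_i$ with probability bounded below. When both events occur, $s_i=(\gamma_i\cdot\xi)/(\gamma_0\cdot\xi)$ defines a bounded holomorphic map on $V_2$ that changes distances by at most $\kappa/10$. For $z\in V_1$, it is proper on $X=\{\xi\in V_2:|s(\xi)-s(z)|<\kappa/2\}$. Its fibers are compact analytic subsets of an affine chart, and so are finite.

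Each center is served with probability bounded below. So for some choice of boundedly many samples, at most $\delta'N/2$ centers are not served. Add these to $E$.
\end{proof}

Let $t=(t_1,\dots,t_n)$ be real rational functions of level at most $m$ with $dt=dt_1\wedge\dots\wedge dt_n\ne0$. Clearing denominators turns $dt$ into a section of $\omega_V+2nmL$. Since $L$ is admissible, there is a nonzero real section $P_t$ of a bounded multiple of $L$ such that $t$ is a local biholomorphism on the affine variety $V_t=\{P_t\ne0\}$. For the same reason, the level of $\partial g/\partial t_i$ is bounded in terms of $n$, $m$ and the level of $g$.

The next lemma is the only place where the absence of real points is used.

\begin{lem}\label{lem:sheet}
Let $t$ be as above, $a\in\re^n$ and $\varrho>0$. There are a set $E$ and a list of at most $C$ real rational functions of level at most $C$ with the following property. For every inverse branch $\psi:B(a,\varrho)\to V_t$ of $t$ with $\psi(a)\notin E$, some $g$ in the list satisfies $g\circ\psi=F_1/F_2$, where the $F_j$ are holomorphic with $L^2$ norm at most $C$, and
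\[
|F_1(a)-i|\le1/4,\qquad|F_2(a)-1|\le1/4 .
\]
\end{lem}
\begin{proof}
Let $\mc H$ be the space of holomorphic functions on $V_t$ with
\[
\|F\|^2=\int|F|^2(1+|t|^2)^{-n-2}|dt|^2<\infty .
\]
If $Q$ is a common denominator of $t$, then $Q^{n+2}F\,dt$ is square integrable, and extends holomorphically to $V$. So $\dim\mc H\le CN$, and quotients of real elements of $\mc H$ have bounded level. Here $F$ is real if it equals $F^*(z)=\overline{F(\bar z)}$.

Let $F$ be a standard Gaussian real element of $\mc H$. There are at most $CN$ inverse branches, with disjoint images, and $\mathbb E\|F\|^2=\dim\mc H$. So for all but $\delta'N/2$ of them, $\mathbb E\int|F\circ\psi|^2$ is bounded. For these, the variance of $F(\psi(a))$ is bounded as well.

The points $\psi(a)$ and $\overline{\psi(a)}$ are distinct, and both lie over $a$. Let $\chi$ be a fixed cutoff function on the ball, equal to $1$ near $a$. Transplant it to the image of $\psi$, and extend it by zero. Solve $\bar\partial w=\bar\partial\chi$ by Theorem~\ref{thm:hor}, with $\varphi=2n\log|t-a|$. Then $w$ vanishes on $t^{-1}(a)$. So $G=\chi-w\in\mc H$ has bounded norm, and equals $1$ at $\psi(a)$ and $0$ at $\overline{\psi(a)}$. The real elements $G+G^*$ and $i(G-G^*)$ take the values $1$ and $i$ at $\psi(a)$.

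Hence the covariance of $F(\psi(a))\in\re^2$ is bounded above and below. With probability bounded below, two independent copies of $F$ give functions $F_1,F_2$ as required. Take boundedly many samples, and put $\psi(a)$ in $E$ for each branch that is not served.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:few}}

Suppose no $m$ works. Choose a counterexample for each $m$, and let $(V,L,S)$ be the resulting internal triple.

\smallskip\noindent
{\it Step 1: an almost real point.}
We build a countable field $\mc F$ of internal real rational functions of finite level, and a countable set $\mc P$ of nonzero real sections of finite multiples of $L$. Start with the functions of Lemma~\ref{lem:coord}, and close under the following operations.
\begin{itemize}
\item Put a numerator and a denominator of each nonzero $g\in\mc F$ in $\mc P$.
\item For $t\in\mc F^n$ with $dt\ne0$, put $P_t$ in $\mc P$ and all $\partial g/\partial t_i$ in $\mc F$.
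\item For each such $t$ and all rational $a,\varrho$, put the functions of Lemma~\ref{lem:sheet} in $\mc F$.
\end{itemize}
Also apply Lemma~\ref{lem:vol} to every tuple from $\mc F$ and every $P\in\mc P$. There are countably many applications of the lemmas. Use $\delta'=2^{-j}\delta$ in the $j$-th one, and call its exceptional set $E_j$.

Call $z\in V$ almost real if no $P\in\mc P$ vanishes at $z$ and $\mc F(z)$ is almost real. The conclusion of the theorem fails for any finitely many functions in $\mc F$ and any finite union of the $E_j$. It fails on an open set, so it fails off any finite number of divisors. By saturation, there is an almost real $z_0$ with $\dist(z_0,E_j)>\eta$ for all $j$.

Lemma~\ref{lem:coord} gives $s\in\mc F^M$, a neighborhood $X\subset B(z_0,\eta/2)$ of $z_0$, and a standard ball $D$ around $\st s(z_0)$ such that $s:X\to D$ is finite and proper.

\smallskip\noindent
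{\it Step 2: exceptional values.}
For $t\in\mc F^c$ with $0\le c\le n$, let $G_t\subset X\times(\P^1)^c$ be the closure of the graph of $t$. Push forward the cycle $G_t$, and the divisor on it of each $P\in\mc P$, by the finite proper map $(s,t)$. The images have finite volume by Lemma~\ref{lem:vol}. By Bishop's theorem, their standard parts in $D\times(\P^1)^c$ are analytic cycles $Y_t$ and $Y_{t,P}$, of dimensions $n$ and $n-1$.

By descending induction on $c$ and Fubini's theorem, choose Borel null sets $Z(t)\subset\re^c$ such that for $a\in\re^c\setminus Z(t)$:
\begin{itemize}
\item[(i)] the fibers of $Y_t$ and of every $Y_{t,P}$ over $a$ have dimensions at most $n-c$ and $n-c-1$, respectively;
\item[(ii)] if $c<n$, the set $\{b\in\re:(a,b)\in Z(t,g)\}$ is null for every $g\in\mc F$.
\end{itemize}
For $c=0$, the set $Z(t)$ is empty.

\smallskip\noindent
{\it Step 3: moving the point.}
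We claim that for each $c\le n$ there are $t\in\mc F^c$ and an almost real $z\in X$ with
\[
p=\st s(z)\in D,\qquad a=\st t(z)\in\re^c\setminus Z(t).
\]
For $c=0$, take $z_0$. Suppose the claim holds for $c$, and put $e=n-c$.

By (i), there is a linear map $\lmd:\cpx^M\to\cpx^e$ over $\Q$ such that $p$ is an isolated point of $\{\lmd=\lmd(p)\}$ in the fiber of $Y_t$ over $a$. Put $y=\lmd(s)\in\mc F^e$. Choose a small standard ball $D'\Subset D$ around $p$, and then a small standard polydisc $\Pi$ around $(a,\lmd(p))$. Then
\begin{equation}\label{eq:cover}
\pi=(t,y):\ G'=G_t\cap\{s\in D',\ \pi\in\Pi\}\longrightarrow\Pi
\end{equation}
is a proper branched covering. Its degree is finite by the volume bound. In particular $d\pi\ne0$, and $P_\pi\in\mc P$.

Let $e\ge1$. For $P\in\mc P$, the divisor $\pi_*(\dv P)$ has finite volume. By (i), its standard part does not contain $\Pi\cap\{t=a\}$. So for almost every $v\in\re^e$, none of these countably many standard parts contains the line through $(a,\lmd(p))$ in the direction $(0,v)$. Choose such a $v$, small and algebraically independent over $\st\mc F(z)\cap\re$, so that the disc
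\[
\{\pi(z)+x\,(0,v):\ |x|<1\}
\]
lies in a standard compact subset of $\Pi$. The disc meets each $\pi_*(\dv P)$ in finitely many points, counted with multiplicity.

Let $\Lambda$ be the normalization of the component through $z$ of the preimage of this disc. The map $x$ on $\Lambda$ has finite degree. Each $P\in\mc P$ has finitely many zeros on $\Lambda$, because its order at a point is at most the order of its local norm on the disc. Let $\mc N$ be the set of all these zeros. It contains the critical points of $x$, which are zeros of $P_\pi$.

Since $z\notin\mc N$, restriction embeds $\mc F$ in the meromorphic functions on $\Lambda$. We have $d/dx=\sum v_i\,\partial/\partial y_i$ and $y_1=y_1(z)+v_1x$, so (A1) and (A2) hold. Proposition~\ref{prop:curve} gives $g\in\mc F$ whose standard parts at almost real points of $\Lambda$ fill an interval. The tuple $t$ is constant on $\Lambda$. By (ii), one of these points proves the claim for $(t,g)$.

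\smallskip\noindent
{\it Step 4: the contradiction.}
Take $c=n$. By (i), no $Y_{t,P}$ has a point over $a$. After shrinking $\Pi$, the covering \eqref{eq:cover} therefore lies in $V_t$ and is unramified. So $z$ lies on an inverse branch $\psi:B(a_0,\varrho)\to X\cap V_t$, where $a_0\in\Q^n$, $\varrho\in\Q$, and the ball contains $a$. The point $\psi(a_0)$ is within $\eta/2$ of $z_0$, so it is not exceptional. Lemma~\ref{lem:sheet} gives $g\in\mc F$ such that the standard part of $g\circ\psi$ is a meromorphic function $\st F_1/\st F_2$ on the ball, with a nonreal value at $a_0$.

By (i) again, $g\circ\psi$ omits $0,1,\infty$ on a standard neighborhood of $a$. Replacing $g$ by $1/g$ if necessary, we may assume that it is finite near $a$. The derivatives of its standard part at $a$ are the numbers $\st(\partial^\alpha g/\partial t^\alpha)(z)$. They are real, because $z$ is almost real. So the standard part is real at all real points of the ball where it is defined. This contradiction proves Theorem~\ref{thm:few}. \qed

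\section{Sums of squares on a variety without real points}\label{sec:sos}

\begin{theorem}\label{thm:main}
For every $n\ge1$ there is an integer $C(n)$ with the following property. Let $V$ be a smooth, projective, geometrically irreducible real variety of dimension $n$ without real points. Let $L$ be very ample with $h^0(L-\omega_V)>0$. Then there are $h_1,\dots,h_r\in H^0(C(n)L)$, not all zero, with $h_1^2+\dots+h_r^2=0$.
\end{theorem}

We first convert an inequality at complex points into an SOS identity.

\begin{lem}\label{lem:sos}
Let $L$ be admissible. Let $T\ne0$ be a tuple from $H^0(aL)$, and let $F\in H^0(aL)$ satisfy $|F|\le\theta|T|$ on $V$. Then there is a nonzero tuple $h$ from $H^0(((n+1)(a+1)+1)L)$ such that
\[
(h\cdot h)\big((n+1)\theta^2\,T\cdot T-F^2\big)\quad\text{is SOS.}
\]
\end{lem}
\begin{proof}
Put $A=aL$ and $B=(n+1)L$, and give $B$ a real Fubini--Study metric. Let $\mc H$ be the space of real sections of $\omega_V+(n+1)A+B$ with $\|u\|^2=\int|u|^2|T|^{-2(n+1)}<\infty$. It contains $T_j^{n+1}H^0(\omega_V+B)$, so it is nonzero by \eqref{eq:A}.

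By Theorem~\ref{thm:sko}, for $u\in\mc H$ the equation $Fu=\sum T_ju_j$ has a solution with $\sum\|u_j\|^2\le(n+1)\theta^2\|u\|^2$. The solution of least norm is real and linear in $u$. For an orthonormal basis $h$ of $\mc H$, this gives $Fh=Q\,(T\otimes h)$, where $Q$ is a real matrix with $Q^TQ\preceq(n+1)\theta^2I$. The displayed expression is the positive semidefinite form $(n+1)\theta^2I-Q^TQ$ evaluated at $T\otimes h$. Finally, multiply $h$ by a nonzero section of $L-\omega_V$.
\end{proof}

\begin{lem}\label{lem:split}
Let $0<\delta\le1/4$. There is an integer $b=b(n,\delta)$ such that for all $V,L,S$ as in Section~\ref{sec:var}, the following holds. After an orthogonal change of basis, $S=(u,w)$, where $u$ has at most $2\delta N$ entries, and
\[
(h\cdot h)\,(u\cdot u-w\cdot w)\quad\text{is SOS}
\]
for a nonzero tuple $h$ from $H^0(bL)$.
\end{lem}
\begin{proof}
Choose $\eta\le1/4$ with $(n+1)\eta^4\le1/4$. Take $g_i=P_i/Q_i$ and $E$ from Theorem~\ref{thm:few}, and let $T=\bigotimes_i(P_i,Q_i)$. The ratio $|P_i^2+Q_i^2|/(|P_i|^2+|Q_i|^2)$ is a continuous function of $g_i\in\P^1(\cpx)$. It is at most $1$, with equality only on $\P^1(\re)$. So for some $l$ depending only on $m$ and $\eta$,
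\[
|T\cdot T|^l\le\eta^2|T|^{2l}\qquad\text{where }\dist(z,E)>\eta .
\]
Let $u$ be the coordinates along the real span of the real and imaginary parts of the points of $E$. Then $|w|\le\eta|S|$ where $\dist(z,E)\le\eta$. Hence, on all of $V$,
\[
|(w\cdot w)(T\cdot T)^l|\le\eta^2\,|S^{\otimes2}\otimes T^{\otimes2l}| .
\]
By Lemma~\ref{lem:sos}, there is a tuple $h'\ne0$ such that $(h'\cdot h')(T\cdot T)^{2l}\big((S\cdot S)^2-4(w\cdot w)^2\big)$ is SOS. The last factor equals $(u\cdot u+3\,w\cdot w)(u\cdot u-w\cdot w)$. Take $h=h'\otimes T^{\otimes2l}\otimes(u,\sqrt3\,w)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume \eqref{eq:hilb}. It allows us to choose $\delta=\delta(n)$ so that
\begin{equation}\label{eq:delta}
h^0(tL)>4\delta\,h^0(2tL)\qquad\text{for all }t\ge1 .
\end{equation}
Let $b=b(n,\delta)$. Suppose that zero is not a nontrivial sum of squares of elements of $H^0((2b+1)L)$. By convex separation, there is a linear functional $\ell$ with $\ell(h^2)>0$ for all nonzero $h\in H^0((2b+1)L)$.

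We choose the basis $S$ according to $\ell$. Put $\mc M=H^0(2bL)$, and start from any basis $S$. For a symmetric $N\times N$ matrix $A$, let $G(A)$ be the matrix of the quadratic form $v\mapsto\ell(v^2\,S^TAS)$ on $\mc M$. Since $V$ is irreducible, $G(A)\succ0$ for all nonzero $A\succeq0$. So the scale invariant function
\[
\frac{\log\det G(A)}{\dim\mc M}-\frac{\log\det A}{N}
\]
tends to $+\infty$ at the boundary of $\{A\succ0,\ \tr A=1\}$, and has a minimum. Change $S$ so that the minimum is at $A=I$. Differentiation gives
\begin{equation}\label{eq:bal}
\tr\big(G(I)^{-1}G(A)\big)=\frac{\tr A}{N}\,\dim\mc M\qquad\text{for all symmetric }A .
\end{equation}

Apply Lemma~\ref{lem:split} to this $S$. Put $p=u\cdot u-w\cdot w$, and let $A$ be the projection onto the coordinates $u$. The eigenvalues of $G(I)^{-1}G(A)$ are nonnegative. By \eqref{eq:bal}, at most $4\delta\dim\mc M$ of them are $1/2$ or more. So $\ell(pv^2)$ is negative definite on a subspace $\mc M_-\subseteq\mc M$ of codimension at most $4\delta\dim\mc M$.

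Let $h=(h_1,\dots,h_r)$ be the tuple from the lemma. Our supposition implies $h\cdot h\ne0$. Choose real symmetric Clifford matrices $\Gamma_1,\dots,\Gamma_r$ of some size $k$, so that they anticommute and $\Gamma_i^2=I$. The matrix $H=\sum h_i\Gamma_i$ satisfies $H^TH=(h\cdot h)I$. So it maps $H^0(bL)^k$ injectively to $\mc M^k$. By \eqref{eq:delta}, there is a vector $v$ with $0\ne Hv\in\mc M_-^k$. Since $(h\cdot h)p$ is SOS,
\[
0>\ell\big(p\,(Hv\cdot Hv)\big)=\ell\big((h\cdot h)\,p\,(v\cdot v)\big)\ge0 .
\]
This is a contradiction. So the theorem holds with $C(n)=(n+2)(2b+1)$.
\end{proof}

\section{Polynomials nonnegative on $\re^n$}\label{sec:Rn}

For polynomials $g_1,\dots,g_s\in\re[x_1,\dots,x_n]$, fix positive even integers $d_i\ge\deg g_i$, and put $D=d_1+\dots+d_s$. For $\alpha\in\{0,1\}^s$, write $g^\alpha=\prod g_i^{\alpha_i}$.

\begin{prop}\label{prop:strict}
If the system $g_1>0,\dots,g_s>0$ has no solution in $\re^n$, then
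\[
\sum_{\alpha\in\{0,1\}^s}g^\alpha\sigma_\alpha=0
\]
for SOS polynomials $\sigma_\alpha$, not all zero, with $\deg\sigma_\alpha+\sum_i\alpha_id_i\le C(n)D$.
\end{prop}
\begin{proof}
Homogenize $g_i$ to degree $d_i$. The system of forms has no solution either, since its solution set is open. We look for an identity of forms of degree $C(n)D$. The tuples $g$ that admit one form a closed set, because SOS cones are closed and $(\sigma_\alpha)$ can be normalized to have norm $1$.

Replace $g_i$ by $g_i-\eps(x_0^2+\dots+x_n^2)^{d_i/2}$, and perturb slightly. We may thus assume that the $g_i$ are not simultaneously nonnegative at any point of $\P^n(\re)$, and that they define smooth hypersurfaces meeting transversally. The second condition excludes only the zero sets of the discriminants of subfamilies, studied in \cite{Nie}.

Let $V\to\P^n$ be the covering given by $y_i^2=g_i$ for $1\le i\le s$, where $y_i$ has degree $d_i/2$. It is smooth and has no real points. The sections of $\mc O_V(j)$ are the homogeneous expressions $\sum_\alpha y^\alpha a_\alpha(x)$ of degree $j$. In particular $h^0(\mc O_V)=1$, so $V$ is geometrically irreducible. The bundle $L=\mc O_V(D/2)$ is very ample, since over $x_j\ne0$ its sections divided by $x_j^{D/2}$ include all the affine coordinates. By the ramification formula, $L-\omega_V=\mc O_V(n+1)$, which has sections.

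Theorem~\ref{thm:main} gives a nontrivial identity $\sum_j\big(\sum_\alpha y^\alpha a_{j\alpha}\big)^2=0$ of degree $C(n)D$. Its component free of $y$ is $\sum_\alpha g^\alpha\sum_ja_{j\alpha}^2=0$.
\end{proof}

\begin{theorem}\label{thm:H17}
Let $d\ge2$ be even. A polynomial $f$ of degree at most $d$ is nonnegative on $\re^n$ if and only if $qf$ is SOS for a nonzero SOS polynomial $q$ with
\[
\deg q\le(C(n)-1)\,d .
\]
Consequently, $\beta(n,d)=\Theta(d)$ as $d\to\infty$, for every fixed $n\ge2$.
\end{theorem}
\begin{proof}
Sufficiency is clear. For necessity, Proposition~\ref{prop:strict} with $g_1=-f$ gives $\sigma_0=f\sigma_1$, and necessarily $\sigma_1\ne0$. The linear lower bound for $n=2$ is in \cite{BSV}. It persists for $n>2$: if $f$ involves two variables, then taking lowest order terms in the other variables and specializing these gives a multiplier in two variables.
\end{proof}

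Writing $f=q\cdot(qf)/q^2$ expresses $f$ as a sum of squares of rational functions whose numerators and denominators have degree at most $C(n)\,d$. By Tarski's transfer principle, the same bound holds over every real closed field.

\section{Polynomials positive on a compact set}\label{sec:K}

Let $\mc T_k$ be the set of sums $\sum_\alpha g^\alpha\sigma_\alpha$ with $\sigma_\alpha$ SOS and every term of degree at most $k$.

\begin{cor}\label{cor:compact}
Let $K=\{x\in\re^n:g_1\ge0,\dots,g_s\ge0\}$, where $g_1=\varrho^2-\|x\|^2$ with $\varrho>0$.
\begin{itemize}
\item[(i)] $K$ is empty if and only if $-1\in\mc T_{(C(n)+1)D}$.
\item[(ii)] Let $d\ge2$ be even, and put $k=(C(n)+1)(D+d)$. A polynomial $f$ of degree at most $d$ is positive on $K$ if and only if $\tau_1f=1+\tau_0$ for some $\tau_0,\tau_1\in\mc T_k$.
\end{itemize}
\end{cor}
\begin{proof}
Sufficiency is clear, and (ii) follows from (i) by adding the constraint $-f\ge0$. Suppose $K$ is empty, and put $\mc T=\mc T_{(C(n)+1)D}$. By compactness, the system $g_i+\eps>0$ has no solution for some $\eps\in(0,1)$. Proposition~\ref{prop:strict} gives a nontrivial identity $\sum(g+\eps)^\alpha\sigma_\alpha=0$.

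Because of the ball constraint, $1$ is an interior point of $\mc T_D$ in the space of polynomials of degree at most $D$. Also $(g+\eps)^\alpha-\eps^s\in\mc T_D$. So for all small $y\in\re^n$,
\[
(g(x+y)+\eps)^\alpha-\eps^s/2\in\mc T_D .
\]
Multiplying by $\sigma_\alpha(x+y)$ and summing gives $-\sum\sigma_\alpha(x+y)\in\mc T$. Hence there is a polynomial $p\ne0$ with $-p(x+y)^2\in\mc T$ for all small $y$. The span of these translates contains all derivatives of $p$, so $1=\sum_jc_j\,p(x+y_j)$ for suitable $c_j$ and $y_j$. By Lagrange's identity, $(\sum c_j^2)\sum p(x+y_j)^2-1$ is SOS. Therefore $-1\in\mc T$.
\end{proof}

Part (ii) describes the whole interior of $P_d(K)$ by certificates of one degree, linear in $d$.

\section{Conclusions and discussions}

In any fixed number of variables, nonnegativity on $\re^n$ and positivity on a compact set with a ball constraint have certificates whose degree is proportional to that of the input. For ternary forms this closes, up to a constant factor, the gap between Hilbert's quadratic bound and the linear lower bound of \cite{BSV}.

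The proof gives no value for $C(n)$, even for $n=2$, because Theorem~\ref{thm:few} is obtained by contradiction in an ultrapower. In particular, it gives no explicit bound for fixed $d$ and growing $n$, and it does not limit the number of squares to a function of $n$. The examples of \cite{BGP} show that $C(n)$ grows at least linearly. Whether it can be taken polynomial in $n$ is left open.

\end{document}
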